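\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}

\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\trace}{trace}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\Q}{\mathscr Q}
\newcommand{\T}{\mathscr T}

\begin{document}

\title{Taut subsets of Euclidean space with finite Betti sum are analytic
submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
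\maketitle

\begin{abstract}
A compact subset of Euclidean space is taut if the \v Cech homology of its
intersection with each closed ball, closed half-space, and complement of an
open ball injects into the homology of the whole set. We prove that every
connected taut set with finite Betti sum is a real analytic, semialgebraic
submanifold. This solves Kuiper's smoothness problem for taut neighbourhood
retracts in all dimensions. The main step is a uniform estimate for the
minimax values of distance functions.
\end{abstract}

\paragraph{MSC-classes 2020.} 53C42 (Primary); 52A30, 49Q15, 14P20
(Secondary)

\section{Introduction}

How much regularity can be read off from the way a closed set meets balls?
For an arbitrary closed set, Menne and Santilli \cite{MS19} obtained
second-order rectifiability of the strata defined by touching balls. We show
that a classical, purely topological condition on the intersections with balls
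forces analyticity at every point. Throughout, $H^*$ is \v Cech cohomology with
coefficients in a fixed field $\F$. A compact set $X\subset\R^n$ is called
\emph{taut} if $H^*(X)\to H^*(X\cap B)$ is onto whenever $B$ is a closed ball,
a closed half-space, or the complement of an open ball. By duality, this is
the injectivity condition of the abstract.

\begin{citing}[Regularity theorem for taut sets
$\mathrm{(see~\ref{thm:main})}$]
Suppose $X$ is a compact taut subset of $\R^n$ and $\dim H^*(X)<\infty$.

Then, $X$ has finitely many components, and each of them is a semialgebraic,
real analytic submanifold of $\R^n$ without boundary.
\end{citing}

In particular, this applies to taut compact absolute neighbourhood retracts,
and hence to taut topological embeddings of closed manifolds. The finiteness
hypothesis is needed: removing from a round two-sphere a dense union of open
round discs with disjoint closures leaves a taut set. Half-spaces alone do not
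suffice either, as the boundary of a convex polytope shows.

Two results carry the proof. The first is quantitative. It is stated for the
submanifolds of class $C^{1,1}$ to which the problem is reduced
in~\ref{thm:c11}.

\begin{citing}[Separation of critical values
$\mathrm{(see~\ref{thm:separation}~and~\ref{cor:special})}$]
Suppose $X$ is a compact connected taut submanifold of $\R^n$ of class
$C^{1,1}$ and of positive dimension.

Then, there exists $\varepsilon>0$ with the following property. For each
$x\in X$ and each normal vector $v$ at $x$, there is a set $S$ of fewer than
$\dim H^*(X)$ real numbers such that, for all $\lambda\in\R$, every nonzero
critical value of
\[
 X\ni y\mapsto v\bullet(y-x)+\lambda|y-x|^2/2
\]
has modulus at least $\varepsilon\dist(\lambda,S)$.
\end{citing}

This estimate makes the principal curvatures Lipschitzian, so that $X$ is of
class $C^2$. It also implies that the critical sets of squared distance
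functions consist of taut submanifolds, and that none of these is small unless
it is a point. Consequently, $X$ contains circles of bounded curvature in a
full set of orthogonal directions at each point. Bernstein's inequality on
these circles shows that $X$ is semialgebraic.

The second result removes the remaining singularities. It is proven by blowing
up the normal bundle along a critical manifold. We state it here in a
simplified form.

\begin{citing}[Propagation of analyticity
$\mathrm{(see~\ref{thm:propagation})}$]
Suppose the regularity theorem holds for taut sets of dimension at most $m$,
$X$ is as in the preceding statement, and $K$ is an $m$ dimensional component
of the critical set of a squared distance function on $X$.

Then, $X$ is analytic near every point of $K$ provided it is analytic near one
point of $K$.
\end{citing}

\paragraph{Connection to taut submanifolds}
Tautness originates in the work of Banchoff \cite{Ban70} and of Carter and West
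\cite{CW72}; see \cite{CR15} for an account. Kuiper \cite{Kui84} studied it
for compact sets, with $\F=\mathbf Z/2\mathbf Z$, and classified the taut
absolute neighbourhood retracts in three-space. Two problems go back to that
paper: whether such sets are smooth in every dimension, and whether smooth taut
submanifolds are algebraic. The second was solved up to dimension four by
Cecil, Chi, and Jensen \cite{CCJ08} and in general by Chi \cite{Chi11}. As far
as we know, the first has remained open even for topological submanifolds. For
smooth taut submanifolds, the structure of the critical sets is due to Ozawa
\cite{Oza86}. These three papers start from smoothness, and we do not use
their results; the theorems of Ozawa and Chi are recovered along the way.

\paragraph{Connection to the stratification of closed sets}
The estimates of Federer \cite[4.8]{Fed59} and of Menne and Santilli
\cite[4.7, 4.9]{MS19} concern minima of distance functions. They derive
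second-order information from the fact that a nearest point remains nearest
while the centre moves along a normal segment. In the proof of
\ref{lem:crossing}, we apply this mechanism to minimax values of every Morse
index. The new difficulty is to continue through the focal points, uniformly in
the normal line. In the language of \cite{MS19}, our theorem says that a
connected taut set with finite Betti sum has a distance bundle of constant
fibre dimension, and that the countably many submanifolds of class $2$ almost
covering it may be replaced by a single analytic one.

\paragraph{Notation}
We write $\bullet$ for the inner product, and $\mathbf U(x,r)$ and
$\mathbf B(x,r)$ for open and closed balls. For a compact space $A$, we let
$\beta(A)=\dim H^*(A)$ and call $A$ \emph{acyclic} if $\beta(A)=1$. Cohomology
with compact supports is denoted by $H_c^*$. The vector space of all functions
$y\mapsto\lambda|y|^2/2-b\bullet y+c$ on $\R^n$ is denoted by $\Q$. The term
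\emph{Nash} means analytic and semialgebraic. We use the basic facts on
cohomology from \cite{Bre97} and on semialgebraic sets from \cite{BCR98}.

\section{Positive reach}

In this section, we introduce the minimax values and show in \ref{thm:c11}
that the sets under consideration are submanifolds of class $C^{1,1}$. This is
enough for the Morse theory recorded in \ref{lem:morse}.

\begin{definition}
A continuous real function $f$ on a compact space $A$ is \emph{perfect} if
$H^*(A)\to H^*(\{f\le t\})$ is onto for every $t$. We denote by $\T$ the class
of nonempty connected compact $X\subset\R^n$ such that $\beta(X)<\infty$ and
$q|X$ is perfect for every $q\in\Q$.
\end{definition}

\begin{remark}\label{rem:continuity}
A compact taut set with finite Betti sum has finitely many components, and they
belong to $\T$. The cohomology of a decreasing intersection of compact sets is
the direct limit of their cohomologies. Hence, uniform limits of perfect
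functions are perfect; in fact, if $|f_i-f|\le4^{-i}$, then the sets
$\{f_i\le t+2\cdot4^{-i}\}$ decrease to $\{f\le t\}$.
\end{remark}

\begin{definition}
Suppose $X\in\T$, $\beta=\beta(X)$, and $q\in\Q$. For $a=1,\dots,\beta$, we let
\[
 c_a(q)=\inf\{t:\beta(X\cap\{q\le t\})\ge a\},
\]
and we let $c_0(q)=-\infty$, $c_{\beta+1}(q)=\infty$, and $\|q\|=\sup_X|q|$.
\end{definition}

\begin{remark}\label{rem:values}
The kernels of $H^*(X)\to H^*(X\cap\{q\le t\})$ decrease as the sublevel sets
increase. Together with \ref{rem:continuity}, this gives
\[
 \beta(X\cap\{q\le t\})=\card\{a\in\{1,\dots,\beta\}:c_a(q)\le t\}.
\]
For $1\le a\le\beta$, the function $c_a$ is monotone in $q|X$ and positively
homogeneous, and it commutes with the addition of constants. Thus,
$|c_a(q)-c_a(q')|\le\|q-q'\|$. Moreover, the kernel above is locally constant
in $(q,t)$ as long as $t$ differs from all $c_a(q)$.
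\end{remark}

\begin{lemma}\label{lem:point}
Suppose $Z$ is a nonempty compact subset of a sphere in $\R^n$ which meets
every closed half-space in an empty or acyclic set. Then, $Z$ is a point.
\end{lemma}

\begin{proof}
We use induction on the dimension $d$ of the convex hull $C$ of $Z$. If $\ell$
and $h$ are affine and $\ell\ge0$ on $Z$, then $Z\cap\{\ell+\delta h\le0\}$
decreases to $Z\cap\{\ell=0,\,h\le0\}$ as $\delta\downarrow0$. Hence, the
hypothesis passes to the intersection of $Z$ with any supporting hyperplane.
If $d\ge1$, all proper exposed faces of $C$ are therefore points. As $Z$
consists of extreme points of $C$, it equals the relative boundary of $C$,
which is not acyclic.
\end{proof}

\begin{theorem}\label{thm:c11}
Every $X\in\T$ is a submanifold of class $C^{1,1}$ without boundary. Moreover,
there exists $\rho>0$ such that each closed ball of radius at most $\rho$ meets
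$X$ in an empty or acyclic set.
\end{theorem}

\begin{proof}
For $x\in X$, the spaces $H^*(X\cap\mathbf B(x,r))$ are finite dimensional,
the restrictions between them are onto, and their direct limit is $\F$. So
$X\cap\mathbf B(x,r)$ is acyclic for some $r>0$. By tautness, each closed ball
within $\mathbf B(x,r)$ meets $X$ in an empty or acyclic set. Compactness
yields $\rho$.

Suppose $0<\dist(z,X)<\rho$ and $q=|\cdot-z|^2-\dist(z,X)^2$. For affine $h$
and small $\delta>0$, the set $\{q+\delta h\le0\}$ is a ball of radius less
than $\rho$, and its intersection with $X$ decreases to $X\cap\{q=0,\,h\le0\}$.
By \ref{lem:point}, $z$ has a unique nearest point in $X$. Thus, $X$ has reach
at least $\rho$. By \cite[4.8, 4.18]{Fed59}, $T_x=\Tan(X,x)$ is a closed convex
cone, the sets $A_r=r^{-1}(X-x)$ converge locally in Hausdorff distance to
$T_x$ as $r\downarrow0$, and
\begin{equation}\label{eq:federer}
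 \dist(y-x,T_x)\le|y-x|^2/(2\rho)\quad\text{for $x,y\in X$}.
\end{equation}

The nearest point projections from $A_r$ to $T_x$ and from $T_x$ to $A_r$ move
the points of a bounded set by $o(1)$. Projecting segments, we see that their
compositions are homotopic to the inclusions by homotopies with the same
property. Hence, if $U_1,U_2,U_3$ are concentric open balls of strictly
increasing radii and $r$ is small, then
\[
 H_c^*(A_r\cap U_1)\to H_c^*(A_r\cap U_3)
 \quad\text{factors through}\quad H_c^*(T_x\cap U_2),
\]
and the same holds with $A_r$ and $T_x$ interchanged. On the other hand,
$H_c^*(X\cap U)\to H^*(X)$ is injective for every open ball $U$, by tautness.
Therefore, $H_c^*(A_r\cap U)\to H_c^*(A_r\cap U')$ is injective whenever
$U\subset U'$ are open balls.

If $T_x$ were not a linear subspace, then $H_c^*(T_x\cap\mathbf U(0,2))=0$.
For small $r$, we would get $H_c^*(A_r\cap U)=0$ for $U=\mathbf U(0,1)$, hence
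for all smaller balls $U$. This contradicts the interchanged factorisation for
small balls about a point in the relative interior of $T_x$. So $T_x$ is
linear. The two factorisations now show that, for small $r$,
$H_c^*(X\cap\mathbf U(x,r))$ is one dimensional and lies in degree $\dim T_x$.
By injectivity, $\dim T_x$ is locally constant, and \eqref{eq:federer} implies
that $T_x$ is continuous in $x$.

By \eqref{eq:federer}, the orthogonal projection $P$ onto $T_x$ is
bi-Lipschitzian on $X\cap\mathbf B(x,r)$ for small $r$. If $z\in T_x$ is near
$Px$, a minimum point $y$ of $|Py-z|$ on that set lies in $\mathbf U(x,r)$, so
$Py-z$ is orthogonal to $PT_y=T_x$ and vanishes. Thus, $X$ is locally a graph
over an open subset of $T_x$, which is of class $C^{1,1}$ by
\eqref{eq:federer}.
\end{proof}

\begin{remark}
The passage to supporting hyperplanes in \ref{lem:point} is Kuiper's method of
top-sets, see \cite{Kui84}. Criteria for sets of positive reach to be
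submanifolds of class $C^{1,1}$ are given in \cite{Lyt05}.
\end{remark}

\begin{definition}
Suppose $X\in\T$. We let $N=N(X)=\{(x,v):x\in X,\ v\perp T_xX\}$; this is an
$n$ dimensional Lipschitz manifold. For $p=(x,v)\in N$ and $\lambda\in\R$, we
let
\[
 q_{p,\lambda}(y)=v\bullet(y-x)+\lambda|y-x|^2/2 .
\]
At almost every $x$, the tangent plane of $X$ is differentiable. For such $x$,
we denote by $A_p$ the Hessian of $q_{p,0}|X$ at $x$, so that the Hessian of
$q_{p,\lambda}|X$ is $A_p+\lambda$.
\end{definition}

\begin{lemma}\label{lem:morse}
Suppose $X\in\T$. Then, the following three statements hold.
\begin{enumerate}
\item For almost every $q\in\Q$, the function $q|X$ has exactly $\beta(X)$
critical points, and its Hessian exists and is nondegenerate at each of them.
\item For every $q\in\Q$, the set of critical values of $q|X$ is
$\{c_1(q),\dots,c_\beta(q)\}$.
\item On the open set of those $(p,\lambda)\in N\times\R$ for which
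$c_a(q_{p,\lambda})=0$ for exactly one $a$, there is a locally constant
function $\iota$ which almost everywhere equals the number of negative
eigenvalues of $A_p+\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The critical points of $q|X$ correspond to the preimages of $q$ under the
locally Lipschitzian map $(p,\lambda,t)\mapsto q_{p,\lambda}+t$. Almost
everywhere, its Jacobian is a positive multiple of $|\det(A_p+\lambda)|$, hence
nonzero. By the area formula, almost every $q$ has only critical points with an
existing nondegenerate Hessian, and $q_{p,\lambda}$ is such a function for
almost every $(p,\lambda)$.

At such a critical point, the gradient has the form $Hy+o(|y|)$ in a chart.
The critical point remains uniformly isolated under the linear homotopy to the
quadratic part. By continuation \cite{Con78}, it contributes one dimension of
relative cohomology, in the degree given by its index. As $q|X$ is perfect, we
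obtain (1), and (2) for these $q$. For general $q$, both inclusions in (2)
follow by approximation. In (3), we define $\iota$ to be the degree of the one
dimensional space
$H^*(X\cap\{q_{p,\lambda}\le t\},X\cap\{q_{p,\lambda}\le-t\})$ for small $t>0$.
It is locally constant by \ref{rem:values}.
\end{proof}

\section{Separation of critical values}

Our aim in this section is the estimate \ref{thm:separation}. We first show in
\ref{lem:transfer} that one isolated minimax value, viewed as a function of the
centre, controls the number of critical values in a thin shell. Lemma
\ref{lem:cone} uses this to approach a focal point, and Lemma
\ref{lem:crossing} uses it to pass through one. Throughout the section,
$X\in\T$ has positive dimension, $\beta=\beta(X)$, and $\Delta=\diam X$.

\begin{definition}
A \emph{pointed function} is a function $f=q_{p,s}$ together with the point
$x$, where $p=(x,v)\in N$ and $s\in\R$. For $\lambda\in\R$ and $b\in\R^n$, we
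let
\[
 c_a(f;\lambda,b)=c_a\big(f+\lambda|\cdot-x|^2/2-b\bullet(\cdot-x)\big),
 \qquad c_a(f;\lambda)=c_a(f;\lambda,0).
\]
\end{definition}

\begin{remark}\label{rem:pointed}
These functions are Lipschitzian with constant $\Delta^2/2$ in $\lambda$ and
$\Delta$ in $b$. They are nondecreasing in $\lambda$, and for each $\lambda$ at
least one $c_a(f;\lambda)$ vanishes, by \ref{lem:morse}\,(2). Replacing $f$ by
$\sigma^{-1}(f+s|\cdot-x|^2/2)$, with $\sigma>0$, replaces $c_a(f;\lambda)$ by
$\sigma^{-1}c_a(f;s+\sigma\lambda)$. Completing the square, we obtain from
monotonicity that
\begin{equation}\label{eq:monotone}
 c_a(f;\lambda+\mu,b')\ge c_a(f;\lambda,b)-|b'-b|^2/(2\mu)
 \quad\text{for $\mu>0$}.
\end{equation}
For each $a$, $\lambda$, and $b$, there exists $y\in\mathbf B(0,\Delta)$ such
that
\begin{equation}\label{eq:ray}
 c_a(f;\lambda,b)-\mu|y|^2/2\in
 \{c_j(f;\lambda+\mu,b+\mu y):1\le j\le\beta\}\quad\text{for $\mu\in\R$};
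\end{equation}
in fact, take a critical point $x+y$ with value $c_a(f;\lambda,b)$, add
$\mu|\cdot-x-y|^2/2$ to the function, and apply \ref{lem:morse}\,(2).
\end{remark}

\begin{lemma}\label{lem:transfer}
Suppose $f$ is pointed, $1\le a\le\beta$, $r>0$, $\omega>0$,
$D=\mathbf B(0,r)$, $u(b)=c_a(f;1,b)$, and
\[
 c_{a-1}(f;1,b)<-\omega<u(b)<\omega<c_{a+1}(f;1,b)\quad\text{for $b\in D$}.
\]
Suppose also $\lambda'<\lambda<1$, $t,t'\in\R$, the functions
\[
 \tau(b)=t-\frac{|b|^2}{2(1-\lambda)},\qquad
 \tau'(b)=t'-\frac{|b|^2}{2(1-\lambda')}
\]
have modulus at most $\omega$ on $D$, and $\tau\le\tau'$ on $\partial D$. Let
$P=D\cap\{u\le\tau\}$ and $P'=D\cap\{u\le\tau'\}$.

Then, the number
\[
 \card\{j\ge1:c_j(f;\lambda)\le t\}-\card\{j\ge1:c_j(f;\lambda')\le t'\}
\]
is at most the rank of the restriction $H^*(D,P')\to H^*(P,P\cap\partial D)$.
\end{lemma}

\begin{proof}
Assume $x=0$. Let $B$ be a large closed ball about $0$, let
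$g(y,b)=f(y)+|y|^2/2-b\bullet y$, and define subsets of $X\times B$ by
\[
 Y=\{g\le\tau(b)\},\quad Y'=\{g\le\tau'(b)\},\quad
 Y^\pm=\{b\in D,\ g\le\pm\omega\}.
\]
As a function of $b$, the difference $g-\tau$ is convex and attains its minimum
$f(y)+\lambda|y|^2/2-t$ at $b=(1-\lambda)y$. Hence, $Y$ projects by a homotopy
equivalence onto $X\cap\{f+\lambda|\cdot|^2/2\le t\}$, and similarly for $Y'$.
Let $I$ and $I'$ be the kernels of the maps from $H^*(X)$ to $H^*(Y)$ and
$H^*(Y')$. The number to be estimated is $\dim I'-\dim I$. The image of
$H^*(X\times B,Y')$ in $H^*(X)$ is $I'$, so this number is at most the rank of
$H^*(X\times B,Y')\to H^*(Y)$.

Let $Y_0=Y^-\cup(Y\cap\{|b|\ge r\})$. Since $\tau(b)\le\tau'(b)$ for $|b|\ge r$,
we have inclusions of compact pairs
\[
 (Y,\varnothing)\subset(Y,Y_0)\subset(Y'\cup Y^+,Y')\subset(X\times B,Y').
\]
We compute the map induced by the middle inclusion with the Leray spectral
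sequence of the projection onto $B$. The kernels $I^\pm$ of the restrictions
from $X$ to $X\cap\{g(\cdot,b)\le\pm\omega\}$ are independent of $b\in D$ by
\ref{rem:values}, and $I^-/I^+$ is spanned by one class $h\in H^d(X)$.

The stalks of the Leray sheaves are the cohomology groups of the fibres. By
perfectness, the fibre of $(Y,Y_0)$ over $b$ has cohomology $I^-/I^+$ if
$b\in P\setminus\partial D$, and zero otherwise. Likewise, the fibre of
$(Y'\cup Y^+,Y')$ has cohomology $I^-/I^+$ if $b\in D\setminus P'$, and zero
otherwise. In both cases, the Leray sheaf of the pair is a subsheaf of that of
the larger space, and the global section $h$ of the latter generates all its
nonzero stalks. The two sheaves are therefore the constant sheaves $\F$ on
$P\setminus\partial D$ and on $D\setminus P'$, extended by zero and placed in
degree $d$. The morphism between them is the identity over $P\setminus P'$. Up
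to a shift of degree by $d$, the middle inclusion thus induces the restriction
in the statement.
\end{proof}

\begin{lemma}\label{lem:cone}
For every $\omega>0$, there exists $\gamma>0$ with the following property. If
$f$ is pointed, $c_a(f;0)=c_a(f;1)=0$, and $|c_j(f;1)|\ge2\omega$ for $j\ne a$,
then
\[
 c_{a+1}(f;\mu)\ge\gamma\mu\quad\text{for $0<\mu\le1/2$}.
\]
\end{lemma}

\begin{proof}
Choose $r>0$ with $\Delta r<\omega$ and $2r^2\le\omega$, and let
$\gamma=r^2/4$. We apply \ref{lem:transfer} with $\lambda'=0$, $\lambda=\mu$,
and $t=-t'=\gamma\mu$. By \eqref{eq:monotone}, we have $u(b)\ge-|b|^2/2$, so
$P'=\varnothing$ and the rank is at most $1$. At most $a-1$ of the values
$c_j(f;0)$ are negative. Hence, at most $a$ of the values $c_j(f;\mu)$ are less
than or equal to $\gamma\mu$.
\end{proof}

In the sequel, we take locally uniform limits of the functions
$c_j(f;\cdot,\cdot)$, allowing the constants $\pm\infty$ as limits. By
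\ref{rem:pointed}, every sequence of pointed functions has a subsequence for
which these limits exist for all $j$.

\begin{lemma}\label{lem:crossing}
Suppose $f_i$ are pointed, $c_j(f_i;\cdot,\cdot)\to\hat c_j$ as $i\to\infty$
for $j=1,\dots,\beta$, and exactly one of the numbers $\hat c_j(\lambda_0,0)$
vanishes.

Then, for all but finitely many $\lambda<\lambda_0$, exactly one of the numbers
$\hat c_j(\lambda,0)$ vanishes.
\end{lemma}

\begin{proof}
The zero sets of the monotone functions $\hat c_j(\cdot,0)$ are closed
intervals, possibly empty, which cover $\R$. If the assertion failed, we could
consider the highest nondegenerate interval below $\lambda_0$ which is the
intersection of two of them. Translating and scaling as in \ref{rem:pointed},
we may thus assume the following. On $(0,2]$, the function $\hat c_a(\cdot,0)$
vanishes and the others have no zeros. On $[-1,0)$, each $\hat c_j(\cdot,0)$
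has constant sign, and at least two of them vanish. It follows that, whenever
$-1<\lambda<0$ and $t'<0<t$,
\begin{equation}\label{eq:two}
 \card\{j\ge1:c_j(f_i;\lambda)\le t\}-\card\{j\ge1:c_j(f_i;-1)\le t'\}\ge2
\end{equation}
for large $i$. We will contradict this by means of \ref{lem:transfer}.

\emph{Step 1: almost convexity.} The finite limits $\hat c_j$ inherit
\eqref{eq:monotone} and \eqref{eq:ray}. Let
\[
 u(b)=\hat c_a(1,b),\qquad\psi(b)=u(b)+|b|^2/2 .
\]
Since $\hat c_a(0,0)=0$, we have $\psi\ge0=\psi(0)$ by \eqref{eq:monotone}. The
open set $\Omega=\{\hat c_{a-1}<\hat c_a<\hat c_{a+1}\}$ contains
$(0,2]\times\{0\}$. Given $b$, choose $y$ according to \eqref{eq:ray} at
$(1,b)$. If $\mu>0$ and the segment joining the two points
$(1\pm\mu,b\pm\mu y)$ lies in $\Omega$, then the index $j$ in \eqref{eq:ray}
equals $a$ along this segment, by connectedness. Applying \eqref{eq:monotone}
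at its endpoints, we obtain
\[
 |u(b')-u(b)+y\bullet(b'-b)|\le|b'-b|^2/(2\mu)\quad\text{for $b'\in\R^n$}.
\]
As $|y|\le\Delta$, a fixed $\mu>0$ is admissible for all $b$ near $0$. Thus,
$u$ is of class $C^{1,1}$ near $0$, with $\nabla u(b)=-y$. Since
$\nabla u(0)=\nabla\psi(0)=0$, we have $y\to0$ as $b\to0$. So any given $\mu<1$
is admissible for $b$ sufficiently near $0$, and then
\[
 \psi(b')\ge\psi(b)+\nabla\psi(b)\bullet(b'-b)-(\mu^{-1}-1)|b'-b|^2/2 .
\]
Consequently, for some $r_l\downarrow0$, the functions $r_l^{-2}\psi(r_l\cdot)$
converge locally uniformly to a convex function $\psi_\infty\ge0$ with
Lipschitzian gradient. Its zero set $Z$ is convex and contains $0$, and
$\psi_\infty\le\Gamma\dist(\cdot,Z)^2$ for some $\Gamma<\infty$.

\emph{Step 2: choice of a sphere.} Let $T=\Tan(Z,0)$, choose $0<\theta<1$ with
$4\Gamma\theta^2<1/8$, and let
\[
 \Sigma=\mathbf S^{n-1}\cap\{b:\dist(b,T)\le\theta\}.
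\]
The set $\Sigma$ deformation retracts along great circles onto
$T\cap\mathbf S^{n-1}$, which is empty, a sphere, or contractible. Hence,
\begin{equation}\label{eq:one}
 \dim H^*(\mathbf B(0,1),\Sigma)\le1 .
\end{equation}
As $s\downarrow0$, the sets $s^{-1}Z$ increase to a dense subset of $T$. For
small $s$, the function $s^{-2}\psi_\infty(s\,\cdot)$ is therefore less than
$1/8$ on $\Sigma$ and positive on the closure $\Sigma'$ of
$\mathbf S^{n-1}\setminus\Sigma$. Taking $r=sr_l$ with $l$ large, we find
arbitrarily small $r>0$ such that
\[
 \psi<r^2/8\quad\text{on $r\Sigma$},\qquad\psi>0\quad\text{on $r\Sigma'$}.
\]

\emph{Step 3: conclusion.} Fix $\omega>0$ with $|\hat c_j(1,0)|>2\omega$ for
$j\ne a$. Choose $r$ as in Step 2 with $\Delta r<\omega$ and $r^2\le\omega$,
and let $\lambda'=-1$ and $t'=-r^2/16$. Then, choose $\lambda<0$ and $t>0$ so
close to $0$ that
\[
 \kappa=t+\frac{|\lambda|r^2}{2(1-\lambda)}
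\]
is less than $3r^2/16$ and less than $\inf_{r\Sigma'}\psi$. For large $i$, the
hypotheses of \ref{lem:transfer} hold for $f_i$. Let
$\psi_i(b)=c_a(f_i;1,b)+|b|^2/2$. On $\partial D$, the sets $P$ and $P'$ are
given by $\psi_i\le\kappa$ and $\psi_i\le3r^2/16$, respectively. As
$\psi_i\to\psi$ uniformly on $D$, we have
\[
 (P,P\cap\partial D)\subset(D,r\Sigma)\subset(D,P')
\]
for large $i$. By \eqref{eq:one}, the rank in \ref{lem:transfer} is at most
$1$, contrary to \eqref{eq:two}.
\end{proof}

\begin{theorem}\label{thm:separation}
There exists $\varepsilon>0$ such that
\[
 \max_{0\le\lambda\le\mu}\big(|c_a(f;\lambda)|+|c_{a+1}(f;\lambda)|\big)
 \ge\varepsilon\mu
\]
whenever $f$ is pointed, $1\le a<\beta$, and $\mu>0$.
\end{theorem}

\begin{proof}
Otherwise, by translation and scaling, there would be pointed functions $f_i$,
with base points $x_i$, and an index $a$ such that $c_a(f_i;\cdot)$ and
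$c_{a+1}(f_i;\cdot)$ tend to $0$ uniformly on $[-1,0]$.

By a \emph{scale}, we mean a sequence $\sigma_i\ge1$, defined along a
subsequence, such that the functions $c_j(f_i/\sigma_i;\cdot,\cdot)$ have
limits $\hat c_j$. We call it \emph{simple} if, for some $\lambda_0>0$, exactly
one $\hat c_j(\lambda_0,0)$ vanishes. By \ref{lem:crossing}, a simple scale
tends to $\infty$; otherwise, two of the limits would vanish on an interval to
the left of $0$. Also by \ref{lem:crossing}, a simple scale has a \emph{label}:
the unique $j$ such that, for all small $\lambda>0$, only $\hat c_j(\lambda,0)$
vanishes.

Simple scales exist. Indeed, we can choose $\sigma_i$ so that $f_i/\sigma_i$
converges, with its base point, to a pointed function $f$. For large
$\lambda_0$ and small $t>0$, the set $\{f+\lambda_0|\cdot-x|^2/2\le t\}$ is a
ball of radius less than $\rho$, so $c_2(f;\lambda_0)>0$ by \ref{thm:c11}.

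Take a simple scale $\sigma_i$ whose label $j$ is maximal. Multiplying it by a
constant, we assume that only $\hat c_j(\cdot,0)$ has zeros in $(0,2]$. For
large $i$, the function $c_j(f_i;\cdot)$ then vanishes on
$[\sigma_i,2\sigma_i]$, and its least nonnegative zero $m_i$ satisfies
$m_i/\sigma_i\to0$. We apply \ref{lem:cone} to
$\sigma_i^{-1}(f_i+m_i|\cdot-x_i|^2/2)$, with $\omega$ independent of $i$.
Letting $\sigma_i'=1+m_i=o(\sigma_i)$, we obtain
\[
 c_{j+1}(f_i;2\sigma_i')\ge\gamma\sigma_i',\qquad
 c_{j-1}(f_i;2\sigma_i')\le-2\omega\sigma_i
\]
for large $i$. So a subsequence of $\sigma_i'$ is a simple scale, with label
$j'$, say. It tends to $\infty$, whence $m_i/\sigma_i'\to1$. For fixed small
$\lambda>0$ and large $i$, we have $c_j(f_i;\lambda\sigma_i')<0$ by the
definition of $m_i$, whereas $c_{j'}(f_i;\lambda\sigma_i')=0$. Thus, $j'>j$,
contrary to maximality.
\end{proof}

\begin{corollary}\label{cor:special}
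For $p\in N$ and $1\le a<\beta$, there is a unique $s_a(p)\in\R$ such that
$c_a$ and $c_{a+1}$ both vanish at $q_{p,s_a(p)}$. Moreover, the following two
statements hold for $p,p'\in N$ and $\lambda\in\R$.
\begin{enumerate}
\item Each nonzero critical value of $q_{p,\lambda}|X$ has modulus at least
$(\varepsilon/2)\min_a|\lambda-s_a(p)|$.
\item There holds
$|s_a(p')-\lambda|\le(2/\varepsilon)\|q_{p',\lambda}-q_{p,s_a(p)}\|$. In
particular, $s_a$ is locally Lipschitzian.
\end{enumerate}
\end{corollary}

\begin{proof}
As $0$ occurs among the $c_j(q_{p,\lambda})$, two consecutive values never have
opposite signs. So the nondecreasing function
$g(\lambda)=(c_a+c_{a+1})(q_{p,\lambda})$ satisfies
$\max_J|g|\ge\varepsilon|J|$ on every compact interval $J$. It is unbounded on
each half-line, hence has a unique zero $s_a(p)$, and
$|g(\lambda)|\ge\varepsilon|\lambda-s_a(p)|$. This gives (1). Applied at $p'$
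and combined with \ref{rem:values}, it gives (2).
\end{proof}

\section{Critical manifolds}

We now derive the second-order structure of $X$ and describe the critical sets
of members of $\Q$ in \ref{thm:c2}--\ref{thm:taut}. Their behaviour under
blow-up is studied in \ref{def:leaf}--\ref{lem:blowup}, and semialgebraicity
follows in \ref{thm:algebraic}. Throughout the section, $X\in\T$ has dimension
$k\ge1$.

\begin{theorem}\label{thm:c2}
The submanifold $X$ is of class $C^2$. Let
$-\lambda_1(p)\le\dots\le-\lambda_k(p)$ be the eigenvalues of $A_p$. Then, each
$\lambda_j$ is locally Lipschitzian on $N$, and each $p\in N$ has a
neighbourhood whose points $p'$ satisfy
\begin{equation}\label{eq:eigen}
 |\lambda_j(p')-\lambda|\le
 (2/\varepsilon)\|q_{p',\lambda}-q_{p,\lambda_j(p)}\|
 \quad\text{for $\lambda\in\R$}.
\end{equation}
\end{theorem}

\begin{proof}
The function $\iota(p,\cdot)$ of \ref{lem:morse}\,(3) is defined except at the
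points $s_a(p)$. By local constancy and density, for every $p$ it is
nonincreasing, equals $k$ near $-\infty$, and equals $0$ near $\infty$. Define
$\lambda_j(p)=\sup\{\lambda:\iota(p,\lambda)\ge j\}$. As $\iota$ is locally
constant, $\lambda_j$ is continuous and $\lambda_j(p)$ is one of the $s_a(p)$.
Being a continuous selection from finitely many locally Lipschitzian functions,
$\lambda_j$ is locally Lipschitzian. For $p'$ near $p$, we have
$\lambda_j(p')=s_a(p')$ for some $a$ with $s_a(p)=\lambda_j(p)$. So
\eqref{eq:eigen} follows from \ref{cor:special}\,(2).

For almost every $x$ and all normal vectors $v$ at $x$, the numbers
$-\lambda_j(x,v)$ are the eigenvalues of $A_{(x,v)}$. Write $X$ locally as the
graph of a map $w$ of class $C^{1,1}$, with induced metric $g_{lm}$ and normal
fields $v_\alpha=(-\nabla w_\alpha,e_\alpha)$. Almost everywhere,
\[
 \sum_{l,m}g^{lm}\partial_l\partial_mw_\alpha=\trace A_{(x,v_\alpha)}
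 =-\sum_j\lambda_j(x,v_\alpha).
\]
This is a linear elliptic equation for $w_\alpha$ whose coefficients and right
hand side are Lipschitzian. Hence, $w$ is of class $C^2$ by
\cite[Theorem 9.19]{GT01}. By continuity, the $-\lambda_j$ are the eigenvalues
everywhere.
\end{proof}

\begin{corollary}\label{cor:bott}
For every $q\in\Q$, the function $q|X$ is a Morse--Bott function; that is, its
critical set is a finite disjoint union of compact connected submanifolds of
class $C^1$ whose tangent spaces are the kernels of the Hessian.
\end{corollary}

\begin{proof}
Suppose $q=q_{p,\lambda}$, $p=(x,v)$, and $A_p+\lambda$ has nullity $m$. For
$x'\in X$ near $x$, we apply \eqref{eq:eigen} to $p'=(x',v')$, where $v'$ is
the normal part of $\nabla q(x')$. It shows that the Hessian of $q|X$ at $x'$
has $m$ eigenvalues of modulus at most $C(|q(x')|+|\nabla^Xq(x')|)$.

Express $q|X$ as $h(y,z)$ in a chart of class $C^2$ centred at $x$, with
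$y\in\R^m$ and $h_{zz}(0)$ invertible. Solve $h_z(y,z(y))=0$ and let
$F(y)=h(y,z(y))$. Since $\nabla F=h_y$, the function $F$ is of class $C^2$. At
$(y,z(y))$, the matrix $D^2h$ differs from the Riemannian Hessian by
$O(|\nabla F|)$. It is congruent to $D^2F\oplus h_{zz}$, by matrices which are
bounded together with their inverses. Therefore,
\[
 |D^2F|\le C(|F|+|\nabla F|).
\]
As $F(0)=0$ and $\nabla F(0)=0$, Gronwall's lemma gives $F=0$ near $0$. So the
critical set near $x$ is the graph of $z$.
\end{proof}

\begin{remark}\label{rem:reduction}
We call the components in \ref{cor:bott} the \emph{critical manifolds} of $q$.
The preceding reduction can be performed along the whole of a critical manifold
$K$. By approximation, there is a smooth submersion of a neighbourhood of $K$
in $\R^n$ onto a smooth manifold $K_0$ which restricts to a diffeomorphism
$K\to K_0$ of class $C^1$; we identify $K$ with $K_0$. For $q'\in\Q$ near $q$,
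the restriction of $q'$ to the fibre in $X$ over $y\in K_0$ has a unique
critical point $z(y,q')$ near $K$. The map $z$ is of class $C^1$, and
\[
 F_{q'}(y)=q'(z(y,q'))
\]
is of class $C^2$ in $(y,q')$. The critical points of $q'|X$ near $K$
correspond to those of $F_{q'}$, with the same nullity and with indices
differing by a constant. Finally, $F_q$ is constant, and
\begin{equation}\label{eq:reduced}
 \delta_i^{-1}(F_{q+\delta_i\eta_i}-F_q)\to\eta|K\quad\text{in $C^1$}
\end{equation}
whenever $\delta_i\downarrow0$ and $\eta_i\to\eta$ in $\Q$.
\end{remark}

\begin{theorem}\label{thm:taut}
Suppose $q\in\Q$. Then, the critical manifolds $K$ of $q$ belong to $\T$, their
negative normal bundles are orientable over $\F$, and
$\sum_K\beta(K)=\beta(X)$. If $\dim K\ge1$, then $\diam K\ge\varepsilon^{1/2}$.
\end{theorem}

\begin{proof}
Let $o_K$ be the orientation system over $\F$ of the negative normal bundle of
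$K$. The fibrewise Morse lemma and the Thom isomorphism give the Morse--Bott
inequality $\beta(X)\le\sum_K\dim H^*(K;o_K)$. If $q'$ is near $q$ and as in
\ref{lem:morse}\,(1), then the Morse functions $F_{q'}$ on the various $K$ have
$\beta(X)$ critical points altogether. So equality holds in all their Morse
inequalities with coefficients in $o_K$. Since each has a minimum,
$H^0(K;o_K)\ne0$. Hence, $o_K$ is trivial, $\sum_K\beta(K)=\beta(X)$, and
$F_{q'}$ is perfect. By \eqref{eq:reduced} and \ref{rem:continuity}, $\eta|K$
is perfect for every $\eta\in\Q$.

Suppose $\dim K\ge1$, $x\in K$, and $q(x)=0$. By \eqref{eq:reduced}, the
function $q+\mu|\cdot-x|^2/2$ has a positive critical value equal to
$\mu(\max_K|\cdot-x|^2/2+o(1))$ as $\mu\downarrow0$. This value is at least
$\varepsilon\mu/2$ for small $\mu$, by \ref{cor:special}\,(1).
\end{proof}

\begin{remark}
For smooth $X$, \ref{cor:bott} and the tautness of $K$ form Ozawa's theorem
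\cite{Oza86}. As $K\in\T$, all of our results apply to $K$ as well; in
particular, $K$ is of class $C^2$.
\end{remark}

\begin{definition}\label{def:leaf}
If $K$ is a critical manifold of $q$ of positive dimension, we call
\[
 \tilde K=\{(y,\nabla q(y)):y\in K\}\subset N
\]
a \emph{leaf} of $N$ over $K$. We denote by $N^\circ$ the dense open subset of
$N$ on which the multiplicities of the eigenvalues of $A_p$ are locally
constant.
\end{definition}

\begin{remark}\label{rem:blowup}
By \ref{cor:bott}, the leaves through $p=(x,v)$ correspond to the distinct
eigenvalues of $A_p$, and the spaces $T_xK$ are the eigenspaces.

Fix a leaf $\tilde K$ belonging to $q$, let $\lambda$ be the coefficient of
$|y|^2/2$ in $q$, and define $G(y,v)=v-\nabla q(y)$ on the manifold $N$ of
class $C^1$. At the point $p\in\tilde K$ over $y$, the Weingarten equation and
\ref{cor:bott} show that $dG$ has kernel $T_p\tilde K$ and image
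$(T_yK)^\perp$. So $|G|$ is comparable to $\dist(\cdot,\tilde K)$ near
$\tilde K$. Consider sequences with
\begin{equation}\label{eq:sequence}
 p_i=(y_i,v_i)\in N,\quad\delta_i\downarrow0,\quad y_i\to y\in K,\quad
 \delta_i^{-1}G(p_i)\to w .
\end{equation}
Then, $(y,w)\in N(K)$. Every point of $N(K)$ arises in this way, with $p_i$ in
any prescribed dense subset of $N$.

If $\lambda_j(p)=\lambda$, we say that the leaf $\tilde L_i$ through $p_i$
corresponding to $\lambda_j(p_i)$ is \emph{adjacent} to $\tilde K$. The set
$L_i$ is a critical manifold of $q+\delta_i\eta_i$, where
\[
 \delta_i\eta_i=G(p_i)\bullet(\cdot-y_i)+(\lambda_j(p_i)-\lambda)|\cdot-y_i|^2/2 .
\]
As $\lambda_j$ is locally Lipschitzian, the $\eta_i$ are bounded in $\Q$. Along
a subsequence, $\eta_i\to\eta$ with $\nabla\eta(y)=w$. Note that
\begin{equation}\label{eq:G}
 G=\delta_i\nabla\eta_i=O(\delta_i)\quad\text{on $\tilde L_i$}.
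\end{equation}
\end{remark}

\begin{remark}\label{rem:sphere}
Suppose $K\in\T$ has dimension $m\ge1$, $y\in K$, and for every $w\perp T_yK$
some $\eta\in\Q$ with $\nabla\eta(y)=w$ is constant on $K$. Then, $K$ is a
round $m$-sphere; in fact, inversion at $y$ maps $K\setminus\{y\}$ into an
affine $m$-plane.
\end{remark}

\begin{lemma}\label{lem:blowup}
The following two statements hold.
\begin{enumerate}
\item Every leaf through a point of $N^\circ$ lies over a round sphere of
radius at least $\varepsilon^{1/2}/2$.
\item Suppose \eqref{eq:sequence} holds with $p_i\in N^\circ$. Then, along a
subsequence, for each adjacent leaf the spheres $L_i$ converge to a sphere
$L\subset K$ of the same dimension, and $\eta_i\to\eta$. The resulting spaces
$T_yL$ span $T_yK$. If $(y,w)\in N(K)^\circ$, then the sets
$\{(z,\nabla\eta(z)):z\in L\}$ are precisely the leaves of $N(K)$ through
$(y,w)$.
\end{enumerate}
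\end{lemma}

\begin{proof}
To prove (1), suppose $p\in\tilde K\cap N^\circ$ lies over $y$, let
$w\perp T_yK$, and choose a sequence \eqref{eq:sequence}. For large $i$, there
is just one adjacent leaf, and $\dim L_i=\dim K$. So $F_{q+\delta_i\eta_i}$ is
constant, and $\eta|K$ is constant by \eqref{eq:reduced}. Now
\ref{rem:sphere} and \ref{thm:taut} apply.

In (2), the spheres subconverge by (1). The limits are connected sets of
critical points of $q|X$, hence lie in $K$. The sum of the orthogonal
eigenspaces $T_{y_i}L_i$ converges to the eigenspace $T_yK$. By \eqref{eq:G}
and \ref{rem:blowup}, each $L$ lies in the critical manifold $L^*$ of $\eta|K$
through $y$. If $(y,w)\in N(K)^\circ$, then $L^*$ is a sphere by (1), and it
remains to show that $\dim L=\dim L^*$.

Consider a perfect Morse function of class $C^2$ on $K$ which is close to
$\eta|K$ in $C^1$. By the Morse inequalities in isolating neighbourhoods
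\cite{Con78}, near each critical manifold $L'$ of $\eta|K$, of index $d'$, it
has at least $\dim H^l(L')$ critical points of index $d'+l$. By \ref{thm:taut},
applied to $K$, it has no others. Near $L^*$, it thus has exactly two critical
points, whose indices differ by $\dim L^*$.

We apply this to $\delta_i^{-1}(F_{q_i'}-F_q)$, where $i$ is large and $q_i'$
is a sufficiently small perturbation of $q+\delta_i\eta_i$ as in
\ref{lem:morse}\,(1). This function is perfect by the proof of \ref{thm:taut}.
The minimum and the maximum of the reduction of $q_i'$ along $L_i$ are two
critical points near $L^*$ whose indices differ by $\dim L_i$. Hence,
$\dim L=\dim L^*$.
\end{proof}

\begin{corollary}\label{cor:circles}
For each $p=(x,v)\in N$, there are $k$ circles through $x$, of radius at least
$\varepsilon^{1/2}/2$ and mutually orthogonal at $x$, each of which lies in the
projection of a leaf through $p$.
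\end{corollary}

\begin{proof}
For $p\in N^\circ$, take great circles in the spheres of
\ref{lem:blowup}\,(1). For general $p$, pass to limits; a limit circle consists
of critical points of some $q_{p,\lambda}|X$.
\end{proof}

\begin{theorem}\label{thm:algebraic}
The set $X$ is semialgebraic.
\end{theorem}

\begin{proof}
A polynomial $P$ of degree at most $d$ restricts to a trigonometric polynomial
of degree at most $d$ on each circle. By \ref{cor:circles} and Bernstein's
inequality, $|\nabla^XP|\le Cd\sup_X|P|$ on $X$. Hence, $P|X$ is determined by
its values on an intrinsic $(2Cd)^{-1}$-net, and the space of these
restrictions has dimension $O(d^k)$. The Zariski closure of $X$ therefore has
dimension $k$.

Stratify this closure into finitely many connected Nash manifolds, those of
dimension $k$ being relatively open. By invariance of domain, $X$ contains each
$k$ dimensional stratum that it meets. The remaining strata are nowhere dense
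in $X$. So $X$ is the closure of a finite union of strata.
\end{proof}

\begin{remark}
That tangential Markov inequalities force algebraicity was found, for smooth
submanifolds, by Bos, Levenberg, Milman, and Taylor \cite{BLMT95}.
\end{remark}

\section{Propagation of analyticity}

We begin this section with three auxiliary facts of a standard nature. We then
prove in \ref{thm:propagation} that analyticity propagates along leaves, and
deduce the regularity theorem in \ref{thm:main}.

\begin{lemma}[see \cite{Bon69}]\label{lem:touch}
Suppose $B$ is a nonempty proper closed subset of a connected manifold $V$ of
class $C^1$. Then, there are $y\in B$ and a hyperplane in $T_yV$ such that
every curve of class $C^1$ passing through $y$ transversally to this hyperplane
meets $V\setminus B$ arbitrarily near $y$.
\end{lemma}

\begin{proof}
In a chart, take an open ball in $V\setminus B$ whose boundary meets $B$.
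\end{proof}

\begin{lemma}[compare \cite{RY97}]\label{lem:remez}
Suppose $d$ and $j$ are positive integers, $r>0$, and $B$ is a closed ball in
$\R^j$ of positive radius contained in $\mathbf B(0,r/2)$. Then, there exists
$C<\infty$ such that
\[
 \sup\{|h(z)|:z\in\mathbf C^j,\ |z|\le r/2\}\le C\sup_B|h|
\]
whenever $h$ is holomorphic on $\{|z|<r\}$ and $P(z,h(z))=0$ for some nonzero
polynomial $P$ of degree at most $d$.
\end{lemma}

\begin{proof}
Otherwise, there are $h_i$ with left hand side $1$ and $\sup_B|h_i|\to0$, whose
normalised polynomials converge to some $P\ne0$. If $P(z_0,w_0)\ne0$, then, for
large $i$, the $h_i$ omit a fixed disc about $w_0$ on a fixed neighbourhood of
$z_0$. So they form a normal family on
$\Omega=\{|z|<r:P(z,\cdot)\not\equiv0\}$. This set is the complement of a
proper analytic subset, hence connected. As the $h_i$ are bounded for
$|z|\le r/2$, they are locally uniformly bounded on $\Omega$. The maximum
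principle on small complex discs with boundary in $\Omega$ extends this to
$\{|z|<r\}$. A subsequential limit is nonzero and vanishes on $B$, which is
impossible.
\end{proof}

\begin{lemma}\label{lem:formal}
Suppose a semialgebraic function $\phi$, defined on a dense subset of a
neighbourhood of $0$ in $\R^n$, is asymptotic to all orders at $0$ to a formal
power series. Then, $\phi$ agrees near $0$ with a Nash function.
\end{lemma}

\begin{proof}
The series satisfies every polynomial equation that $\phi$ satisfies. So it is
algebraic, and hence is the Taylor series of a Nash germ $\hat\phi$, see
\cite[\S\,8.1]{BCR98}. The function $r\mapsto\sup_{|x|\le r}|\phi-\hat\phi|$ is
semialgebraic and vanishes to infinite order at $0$. It therefore vanishes for
small $r$.
\end{proof}

\begin{definition}\label{def:leafwise}
Suppose $X\in\T$ and $\tilde L$ is a leaf, belonging to $q$, through
$p=(x,v)\in N^\circ$. Let the sphere $L$ have centre $o$ and radius $R$. We
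parametrise $\tilde L$ near $p$ by $e_{p,L}=(e,\nabla q\circ e)$, where
\[
 e(t)=x+\frac{4R^2t+2|t|^2(o-x)}{4R^2+|t|^2}\quad\text{for $t\in T_xL$}.
\]

Suppose $W$ is an open semialgebraic subset of $N$, and $Z$ is an algebraic
subset of $\R^{2n}$ of dimension less than $n$ containing $N\setminus N^\circ$.
A continuous semialgebraic function $\phi:W\setminus Z\to\R$ is \emph{leafwise
analytic on $W$} if, for every compact $C\subset W$, there is $r>0$ with the
following property. Whenever $p\in C\setminus Z$ and $\tilde L$ is a leaf
through $p$, the map $e_{p,L}$ takes $\{|t|<r\}$ into $W$, and
$\phi\circ e_{p,L}$, where defined in that ball, agrees with a holomorphic
function on the complex ball of radius $r$.
\end{definition}

\begin{remark}\label{rem:leafwise}
As $p\notin Z$, the set $e_{p,L}^{-1}[Z]$ is nowhere dense. We freely enlarge
$Z$, and we say that $\phi$ is Nash near a point if it agrees there, off $Z$,
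with a Nash function. Every nowhere dense semialgebraic subset of $N$ lies in
an admissible $Z$. The holomorphic functions above satisfy polynomial equations
of degree bounded independently of $p$ and $L$, so \ref{lem:remez} applies to
them.

Sums of leafwise analytic functions are leafwise analytic. If
$\sigma$ is a linear map on $\R^{2n}$ and $g$ is Nash on an open set containing
$\sigma[W]$, then $g\circ\sigma$ is leafwise analytic on $W$. Indeed, the radii
$R$ are bounded below, so the maps $e_{p,L}$ with $p\in C$ have uniformly
bounded holomorphic extensions to a ball of fixed radius.
\end{remark}

\begin{theorem}\label{thm:propagation}
Suppose $m\ge1$ and all members of $\T$ of dimension at most $m$ are Nash
manifolds. Suppose $X\in\T$, $\tilde K$ is an $m$ dimensional leaf of $N=N(X)$,
$\phi$ is leafwise analytic on $W$, and $\sigma:\R^{2n}\to\R^n$ is a linear map
restricting to a diffeomorphism of class $C^1$ of $W$ onto an open set. Suppose
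$p_0\in\tilde K\cap W$ is a limit of points of $\tilde K$ near which both $N$
and $\phi$ are Nash.

Then, $\phi\circ(\sigma|W)^{-1}$ is Nash near $\sigma(p_0)$.
\end{theorem}

\begin{proof}
We use induction on $m$, and take $q$ and $G$ as in \ref{rem:blowup}. The
manifold $K$ is Nash by \ref{thm:taut}. Shrinking $W$ and composing $\sigma$
with a Nash diffeomorphism, we obtain coordinates
$(y,z)\in V\times\mathbf U(0,r_0)$ on $W$. Here, $V$ is a connected open
semialgebraic subset of $K$, $z\in\R^{n-m}$, and $(y,0)$ corresponds to
$(y,\nabla q(y))$. The coordinates are of class $C^1$, and Nash functions of
them are leafwise analytic by \ref{rem:leafwise}. There is a nonempty open
$U\subset V$ such that $N$ and $\phi$ are Nash near $U\times\{0\}$. Locally
uniformly in $y$,
\[
 G(y,z)=\Lambda(y)z+o(|z|),
\]
where the isomorphism $\Lambda(y):\R^{n-m}\to(T_yK)^\perp$ is continuous and
semialgebraic on $V$, and Nash on $U$.

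We will establish the following assertion. \emph{Suppose $\chi$ is leafwise
analytic on $W$, $d\ge0$, and near $U\times\{0\}$ the function $\chi$ is Nash
and $O(|z|^d)$. Then, $\chi=O(|z|^d)$ near every point of $V\times\{0\}$.
Moreover, off a nowhere dense set, the limit
\[
 \chi_\infty(y,w)=\lim_{\delta\downarrow0}
 \delta^{-d}\chi\big(y,\delta\Lambda(y)^{-1}w\big)
\]
exists and agrees with a Nash function on $N(K)|V$ which is a homogeneous
polynomial of degree $d$ on each fibre.}

Over $U$, the assertion is clear. We assume that the exceptional set $Z$ of
$\chi$ contains $\tilde K$.

\emph{Step 1: the bound.} Let $B$ be the closed set of those $y\in V$ such that
$\chi=O(|G|^d)$ holds in no neighbourhood of $(y,0)$. It does not meet $U$. If
it were nonempty, we could choose $y\in B$ and a hyperplane by \ref{lem:touch},
and $p_i\in W\setminus Z$ tending to $(y,0)$ such that
\[
 \delta_i^{-d}|\chi(p_i)|\to\infty,\quad\text{where $\delta_i=|G(p_i)|$}.
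\]
By \ref{lem:blowup}\,(2), along a subsequence there are adjacent leaves
$\tilde L_i$ whose limit sphere $L$ is transversal to the hyperplane at $y$.
Identify the spaces $T_{y_i}L_i$ with $T_yL$ by isometries tending to the
identity, and take $r$ from \ref{def:leafwise} for a compact neighbourhood of
$(y,0)$. The maps $e_{p_i,L_i}$ converge uniformly, and their limit takes some
closed ball $B'\subset\mathbf B(0,r/2)$ of positive radius into
$(V\setminus B)\times\{0\}$. By \eqref{eq:G}, we have
$|\chi\circ e_{p_i,L_i}|\le C\delta_i^d$ on a dense subset of $B'$. Now
\ref{lem:remez} gives $|\chi(p_i)|\le C'\delta_i^d$, a contradiction.

\emph{Step 2: $\chi_\infty$ is leafwise analytic on $N(K)|V$.} By Step 1, the
semialgebraic function $\Phi(\delta,y,z)=\delta^{-d}\chi(y,\delta z)$ is
bounded near each point of $\{\delta=0\}$. It is continuous except on the set
where $(y,\delta z)\in Z$. That set has dimension at most $n$ in
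$\{\delta>0\}$, so its closure meets $\{\delta=0\}$ in dimension less than $n$.
The closure of the graph of $\Phi$ meets $\{\delta=0\}$ in dimension at most
$n$. Hence, off a set of dimension less than $n$, the cluster set of $\Phi$ at
$(0,y,z)$ is connected and finite, that is, a point. So there is an admissible
exceptional set $Z_\infty$ for $N(K)$ such that $\chi_\infty$ is defined,
semialgebraic, and continuous off $Z_\infty$, and
\begin{equation}\label{eq:limit}
 \delta_i^{-d}\chi(p_i)\to\chi_\infty(y,w)
\end{equation}
whenever \eqref{eq:sequence} holds with $y\in V$ and $(y,w)\notin Z_\infty$; in
that case, $p_i\notin Z$ for large $i$.

Let $(y,w)\notin Z_\infty$, with $y$ in a compact subset of $V$, and choose a
sequence \eqref{eq:sequence}. By \ref{lem:blowup}\,(2) and \eqref{eq:G}, each
leaf of $N(K)$ through $(y,w)$, together with its parametrisation, is the limit
of the images of adjacent leaves $\tilde L_i$ under the maps
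$(y',v')\mapsto(y',\delta_i^{-1}G(y',v'))$. The functions
$\delta_i^{-d}\chi\circ e_{p_i,L_i}$ extend holomorphically to a ball whose
radius $r$ depends only on the compact set. They are uniformly bounded on the
complex ball of radius $r/2$, by Step 1, \eqref{eq:G}, and \ref{lem:remez}. By
\eqref{eq:limit}, a subsequential limit is the required extension of
$\chi_\infty$ along the leaf.

\emph{Step 3: $\chi_\infty$ is Nash.} Let $\Q_K=\{\eta\in\Q:\eta|K=0\}$. The
map $(y,\eta)\mapsto(y,\nabla\eta(y))$ embeds $K\times\Q_K$ as a Nash subbundle
$E$ of $N(K)$.

Suppose first that $E=N(K)$. Then, the leaves of $N(K)$ are the sets
$K\times\{\eta\}$. By Step 2, $\chi_\infty(\cdot,\eta)$ extends to a Nash
function on $V$ for all $\eta$ outside a nowhere dense set. Choose such points
$\eta_1,\dots,\eta_l$ as interpolation nodes for the homogeneous polynomials of
degree $d$ on $\Q_K$, with Lagrange basis $\ell_1,\dots,\ell_l$. The identity
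\[
 \chi_\infty(y,\eta)=\sum_j\ell_j(\eta)\chi_\infty(y,\eta_j)
\]
holds for $y\in U$, hence for $y\in V$ by analytic continuation.

Suppose now that $E\ne N(K)$. A leaf through a point outside $E$ belongs to a
function $\eta$ which is not constant on $K$, so it has dimension less than
$m$. It also avoids $E$. Indeed, if $(y',\nabla\eta(y'))\in E$, then $\eta|K$
equals $\mu|\cdot-y'|^2/2$ plus a constant, with $\mu\ne0$, so that $y'$ is an
isolated critical point.

Let $S$ be the set of points of $(N(K)|V)\setminus E$ near which $\chi_\infty$
is not Nash. If $p\in S$ and $\tilde L$ is a leaf through $p$, then the
component of $p$ in $\tilde L\cap N(K)|V$ lies in $S$. This follows from Step 2
and the induction hypothesis, applied to the Nash manifold $N(K)$. Let $B$ be
the closure in $V$ of the projection of $S$; it does not meet $U$. Applying
\ref{cor:circles} to $K$ and passing to limits, we find $m$ mutually orthogonal
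circular arcs in $B$ through each point of $B$. Hence, $B=\varnothing$ by
\ref{lem:touch}.

Thus, $\chi_\infty$ is Nash on $(N(K)|V)\setminus E$. We may suppose that $V$
was chosen so small that $E|V$ has a trivial Nash complement in $N(K)|V$. Then,
$(N(K)|V)\setminus E$ has one or two components, each with nonempty connected
fibres over all of $V$. By analytic continuation from $U$, on each component
$\chi_\infty$ is a homogeneous polynomial of degree $d$ in the fibre variable,
with coefficients that are Nash on $V$. The coefficients belonging to the two
components agree on $U$, hence on $V$. This proves the assertion.

\emph{Step 4: conclusion.} Applying the assertion with $d=1$ to the components
of $z$, we see that $\Lambda^{-1}$ is Nash on $V$. For general $\chi$, it
follows that the term of degree $d$ in the Taylor expansion with respect to $z$
over $U$ extends to a homogeneous polynomial $P_d(y,z)$ in $z$ whose
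coefficients are Nash on $V$. The function $\chi-P_d$ satisfies the hypotheses
of the assertion with $d+1$ in place of $d$. Starting with $\chi=\phi$ and
$d=0$, we obtain
\[
 \phi=P_0+\dots+P_d+O(|z|^{d+1})\quad\text{near $p_0$, for every $d$}.
\]
So $\phi$ is asymptotic at $p_0$ to a formal power series in the coordinates,
and \ref{lem:formal} applies.
\end{proof}

We are now ready to prove the regularity theorem.

\begin{theorem}\label{thm:main}
Suppose $X$ is a compact taut subset of $\R^n$ with $\beta(X)<\infty$. Then,
$X$ is the disjoint union of finitely many compact connected Nash submanifolds
of $\R^n$ without boundary.
\end{theorem}

\begin{proof}
By \ref{rem:continuity}, we may assume $X\in\T$. We use induction on the
dimension $k$ of $X$, the case $k=0$ being trivial. For $k\ge1$, the set $X$ is
a semialgebraic submanifold of class $C^2$, by \ref{thm:c2} and
\ref{thm:algebraic}. So the set $B$ of points near which $X$ is not Nash is a
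proper closed subset of $X$. Note that $X$ is Nash near $x$ if and only if $N$
is Nash near a given point $(x,v)$, since the projection of $N$ onto $X$ has
constant rank $k$.

Suppose $x\in B$. If $A_{(x,v)}$ were a multiple of the identity for every
normal vector $v$, then $X$ would be a round sphere by \ref{cor:bott} and
\ref{rem:sphere}. So there is $p=(x,v)$ such that all leaves $\tilde K$ through
$p$ have dimension less than $k$.

For such a leaf, consider the set of its points near which $N$ is Nash. This
set is open in $\tilde K$. It is also closed, by \ref{thm:propagation} applied
to the coordinate functions of $\R^{2n}$, with $\sigma$ the orthogonal
projection onto a tangent space of $N$. Since it does not contain $p$, it is
empty, and $K\subset B$. The spaces $T_xK$ span $T_xX$. As this holds at every
$x\in B$, \ref{lem:touch} shows that $B=\varnothing$.
\end{proof}

\begin{corollary}
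Every taut compact connected absolute neighbourhood retract in $\R^n$ is a Nash
submanifold. In particular, this holds for the image of a taut topological
embedding of a closed connected manifold; so a closed topological manifold
without smooth structure has no taut embedding into any Euclidean space.
\end{corollary}

\begin{proof}
A compact absolute neighbourhood retract in $\R^n$ is a retract of a finite
polyhedron, so it has finite Betti sum.
\end{proof}

\begin{remark}
The same conclusions hold for subsets of $\mathbf S^n$ which are taut with
respect to closed spherical balls. Such sets are taut in $\R^{n+1}$, because
each member of $\Q$ agrees with an affine function on the sphere.
\end{remark}

\end{document}
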